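\documentclass[12pt,reqno]{amsart}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}{Proposition}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\O}{\Omega}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Hs}{\mathcal{H}^2}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sN}{\mathsf{N}}
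\newcommand{\sT}{\mathsf{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\no}{\nabla^{\omega}}

\begin{document}

\title[Landau--de Gennes flow with positive anisotropy]{Isotropic--nematic phase transition of the Landau--de Gennes flow with positive elastic anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the Landau--de Gennes gradient flow at the isotropic--nematic transition temperature, in three dimensions and with a positive anisotropic elastic constant $L_2$. In this regime the transition layer is biaxial and has no explicit form. Assume that $0<L_2/L_1\leq\kappa_0$, where $\kappa_0$ is an absolute constant. For well-prepared data we prove that the interface moves by mean curvature, with a coefficient determined by the biaxial profile, and that the limiting director is tangent to it. The director may have defects. We also find the second boundary condition, which closes the limit problem and couples the director to the second fundamental form of the interface. As long as the resulting Oseen--Frank flow has a classical solution, we prove strong convergence to it. The proofs use a calibration of the biaxial layer and a modulated energy transported by a connection.

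\medskip
\noindent\textbf{Keywords:} Landau--de Gennes model, modulated energy, calibration, mean curvature flow, tangential anchoring.

\medskip
\noindent\textbf{Mathematical Subject Classification:} 35B25, 35K57, 35R35, 53E10, 76A15.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At its transition temperature a liquid crystal splits into an isotropic and a nematic region, separated by a thin layer. How the molecules meet this layer is decided by the anisotropy of the elastic energy. Let $\O\subset\R^3$ be a smooth bounded domain and let $\QQ$ be the space of symmetric traceless $3\times3$ matrices. The Landau--de Gennes energy of $Q:\O\to\QQ$ is
\begin{equation}\label{energy}
A_\e(Q)=\int_\O\Big(W(\nabla Q)+\frac1{\e^2}F(Q)\Big)dx,
\end{equation}
where
\[
W(\nabla Q)=\frac12|\nabla Q|^2+\frac\kappa2|\div Q|^2,\qquad F(Q)=\frac12|Q|^2-3\tr Q^3+\frac34|Q|^4 .
\]
Here $\kappa=L_2/L_1$ is the ratio of the two elastic constants, and $F$ is the usual quartic potential at the transition temperature, after scaling. It is non-negative and vanishes exactly at $0$ and on
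\[
\NN=\big\{Q[n]:=n\otimes n-\tfrac13\mathbb I\ \big|\ n\in\mathbb S^2\big\}.
\]
We are concerned with the limit $\e\to0$ of the $L^2$-gradient flow
\begin{subequations}\label{flow}
\begin{align}
\p_tQ_\e&=\mathcal LQ_\e-\e^{-2}F'(Q_\e)&&\text{in }\O\times(0,T),\\
Q_\e(\cdot,0)&=Q_\e^{in}&&\text{in }\O,\\
Q_\e&=0&&\text{on }\p\O\times(0,T),
\end{align}
\end{subequations}
where $F'$ is the gradient of $F$ in $\QQ$ and
\[
(\mathcal LQ)_{ij}=\Delta Q_{ij}+\frac\kappa2\Big(\p_i\p_kQ_{jk}+\p_j\p_kQ_{ik}-\frac23\delta_{ij}\p_k\p_lQ_{kl}\Big).
\]

De Gennes \cite{dG} argued in 1971 that the director $n$ should be normal to the interface if $\kappa<0$ and tangent to it if $\kappa>0$. The second case is the one in which splay costs more than twist, as it does in common nematics. It is also the harder one, because the layer is then biaxial and is not known explicitly. See \cite{PSW,KBAM} for numerical and asymptotic studies, and \cite{PWZZ,WW} for the analysis of one-dimensional profiles.

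For the scalar Allen--Cahn equation, convergence to mean curvature flow is known globally in time \cite{ESS,Ilm}. The proofs depend on maximum principles, which are not available for \eqref{flow}. Two other methods apply while the limiting interface is smooth.

The first is the method of matched expansions \cite{dMS}. Fei, Wang, Zhang and Zhang used it formally in \cite{FWZZ1}, and rigorously for $\kappa=0$ in \cite{FWZZ2}. Dong, Ren and Wang \cite{DRW} treated $-\frac32<\kappa<0$, assuming a smooth solution of the limit system. The static problem for $\kappa<0$ was solved by Lin, Wang and Zhang \cite{LWZ}. The second is the modulated energy method of Fischer, Laux and Simon \cite{FLS}, which Laux and Liu \cite{LL} applied with $\kappa=0$. In all these rigorous results the layer is uniaxial and explicit.

Tangential anchoring has been studied in vector models, by Golovaty, Novack, Sternberg and Venkatraman \cite{GNSV} and by Lin and Wang \cite{LW} in the static case, and by Liu \cite{Liu} in the dynamic case. The paper \cite{Liu} is our starting point. It treats a Ginzburg--Landau simplification of \eqref{energy} with a radial potential, and obtains mean curvature flow and tangential anchoring. In two dimensions and for small anisotropy it also obtains the equation in the bulk. In that model the profile and the law of motion do not depend on the anisotropy, and the boundary condition for the tangential part of the director is left undetermined.

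We know of no convergence result for \eqref{flow} with $\kappa>0$. In this work we prove one, and we determine the complete limit problem.

To state the results we first describe the layer. Put $\gamma=1+\frac23\kappa$, and let $(\su,\sv)$ be the solution of
\begin{equation}\label{ode}
\gamma\su''=\tfrac12\su(\su+1)(\su+2)+\tfrac32\sv^2(\su-3),\qquad \sv''=\sv\big(1-3\su+\tfrac12\su^2+\tfrac32\sv^2\big)
\end{equation}
whose components increase from $0$ to $1$ on $\R$ (see Lemma \ref{lem profile}). For orthogonal unit vectors $n$ and $\nu$,
\begin{equation}\label{Gamma}
\Gamma(z,n,\nu)=\sv(z)\,Q[n]+\tfrac12\big(\sv(z)-\su(z)\big)Q[\nu]
\end{equation}
is a planar front with normal $\nu$ which joins $0$ to $Q[n]$. If $\kappa>0$, then $\su\not\equiv\sv$ and the front is biaxial. We set
\begin{equation}\label{constants}
\begin{gathered}
\sigma=\int_\R\Big(\frac\gamma6\su'^2+\frac12\sv'^2\Big)dz,\qquad m=\int_\R\Big(\frac16\su'^2+\frac12\sv'^2\Big)dz,\\
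\lambda=\frac\sigma m,\qquad \mu=\frac\kappa3\int_\R\su'\sv\,dz .
\end{gathered}
\end{equation}
Thus $\sigma$ is the surface tension and $1/m$ is the mobility. As $\kappa\to0$, we have $\lambda=1+\frac\kappa6+o(\kappa)$ and $\mu=\frac\kappa6+o(\kappa)$.

Let $I_t=\p\O_t^+$, $t\in[0,T]$, be a smooth family of closed embedded surfaces with $\O_t^+\Subset\O$, and put $\O_t^-=\O\setminus\overline{\O_t^+}$. Let $d$ be the signed distance to $I_t$, positive in $\O_t^+$, and let $\nu=\nabla d$. We assume that $I_t$ moves by mean curvature with coefficient $\lambda$:
\begin{equation}\label{mcf}
\p_td=\lambda\Delta d\qquad\text{on }I_t .
\end{equation}
The error in the position of the two phases is measured by
\[
\mathcal P_t(Q)=\int_{\O_t^-}|Q|^2\,dx+\int_{\O_t^+}\dist^2(Q,\NN)\,dx .
\]

\begin{theorem}\label{thm1}
There is an absolute constant $\kappa_0>0$ such that the following holds for $0<\kappa\leq\kappa_0$. Assume \eqref{mcf}, and let $Q_\e^{in}\in H_0^1(\O;\QQ)$ satisfy
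\begin{equation}\label{data}
A_\e(Q_\e^{in})\leq\frac\sigma\e\Hs(I_0)+c_1\Lambda_\e,\qquad \mathcal P_0(Q_\e^{in})\leq c_1\e\Lambda_\e,
\end{equation}
where $1\leq\Lambda_\e\leq1/\e$ and $c_1$ is independent of $\e$. Then
\begin{equation}\label{rate}
\sup_{t\in[0,T]}\Big(\mathcal P_t(Q_\e(t))+\big|\e A_\e(Q_\e(t))-\sigma\Hs(I_t)\big|\Big)\leq C\sqrt{\e\Lambda_\e}.
\end{equation}
If $\Lambda_\e=1$, every sequence $\e_k\downarrow0$ has a subsequence along which $Q_{\e_k}\to Q$ in $C([0,T];L^2(\O))$. For every $t\in[0,T]$ the limit has the following properties.
\begin{enumerate}
\item[(a)] $Q=0$ in $\O_t^-$ and $Q=Q[n]\in H^1(\O_t^+;\NN)$, with norm bounded uniformly in $t$. Moreover $\int_0^T\!\int_{\O_s^+}|\p_tQ|^2\,dxds<\infty$.
\item[(b)] $n\cdot\nu=0$ holds $\Hs$-a.e.\ on $I_t$.
\item[(c)] The layer has the profile \eqref{Gamma}: for $\phi\in C(\overline\O)$ and $h\in C_c(\QQ\setminus(\{0\}\cup\NN))$,
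\begin{equation}\label{layer}
\lim_{k\to\infty}\frac1{\e_k}\int_\O\phi\,h(Q_{\e_k})\,dx=\int_{I_t}\phi\int_\R h\big(\Gamma(z,n,\nu)\big)\,dz\,d\Hs .
\end{equation}
\end{enumerate}
\end{theorem}

The hypothesis \eqref{data} asks for no smoothness of the director. This matters for spherical droplets, on which a tangent director must have singular points.

\begin{prop}\label{prop data}
Let $Q^{in}=Q[n]\in H^1(\O_0^+;\NN)$ satisfy $n\cdot\nu=0$ a.e.\ on $I_0$. Then there are $Q_\e^{in}\in H^1_0(\O;\QQ)$ which satisfy \eqref{data} with $\Lambda_\e=1$ and converge to $\1_{\O_0^+}Q^{in}$ in $L^2(\O)$.
\end{prop}

Condition (b) fixes only one of the two angles of the director on $I_t$. The complete problem for $Q_*=Q[n]$ turns out to be
\begin{subequations}\label{limit}
\begin{align}
\p_tQ_*-\mathcal LQ_*&\perp T_{Q_*}\NN&&\text{in }\O_t^+,\label{limit1}\\
n\cdot\nu&=0&&\text{on }I_t,\label{limit2}\\
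(\nu\times n)\cdot\big(\p_\nu n-\mu\,(\nabla^2d)\,n\big)&=0&&\text{on }I_t,\label{limit3}
\end{align}
\end{subequations}
where $n$ need only be defined locally and up to sign.

\begin{theorem}\label{thm2}
Let $0<\kappa\leq\kappa_0$, assume \eqref{mcf}, and let $Q_*$ be a solution of \eqref{limit} on $[0,T]$ which is smooth up to the boundary. Assume that $Q_\e^{in}$ satisfies \eqref{data} with $\Lambda_\e=1$ and converges to $\1_{\O_0^+}Q_*(0)$ in $L^2(\O)$. Assume also that its modulated energy \eqref{E}, taken with the connection adapted to $Q_*$ in Section \ref{sec bulk}, tends to zero. Then
\[
Q_\e\to\1_{\O_t^+}Q_*\quad\text{in }C([0,T];L^2(\O)),
\]
and $Q_\e(t)\to Q_*(t)$ strongly in $H^1_{loc}(\O_t^+)$ for every $t\in[0,T]$. Such initial data exist for every $Q_*$.
\end{theorem}

Equation \eqref{limit1} is the Oseen--Frank flow for the energy density $W=|\nabla n|^2+\frac\kappa2\big((\div n)^2+|n\times\rot n|^2\big)$. Under the constraint \eqref{limit2}, condition \eqref{limit3} is the natural boundary condition for
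\begin{equation}\label{A0}
A_0(Q)=\int_{\O_t^+}W(\nabla Q)\,dx+\mu\int_{I_t}Q:\nabla^2d\;d\Hs .
\end{equation}
So the layer exerts a torque, which on a convex droplet turns the director towards the direction of largest curvature. Up to a term independent of $n$, the surface energy in \eqref{A0} equals $\mu\int_{\O_t^+}\big(\tr(\nabla n)^2-(\div n)^2\big)dx$. Hence the layer shifts the saddle-splay constant by an amount given by \eqref{constants}. That saddle-splay acts as a curvature coupling is familiar in physics, cf.\ \cite{KZKV}.

We point out the limits of these results. The constant $\kappa_0$ is not explicit. Its smallness is used only in Proposition \ref{prop cal} and Lemma \ref{lem coercive}. Theorem \ref{thm2} assumes a classical solution, as \cite{FWZZ2,DRW} do, and this forces the components of $I_t$ to be tori. An example is a torus of revolution with the azimuthal director. When the director has defects, we do not identify its equation.

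The proofs rest on three ideas.

First, the radial function $\int_0^{|Q|}\sqrt{2\min_{|M|=s}F(M)}\,ds$, which serves as a calibration when $\kappa=0$, does not give the right surface tension when $\kappa>0$. We construct a sharp one. The system \eqref{ode} is cooperative, so on diagonal matrices it is calibrated by a sum of two functions of one variable. This decoupling is the one found by Ghoussoub and Pass \cite{GP} through optimal transport. We extend it to all of $\QQ$ with a strict gain for tilted states. A null Lagrangian then removes the dangerous tangential derivatives. Null Lagrangians also play a role in \cite{LW,LWZ}, but ours depends on the normal.

Second, the mobility is no longer a multiple of the calibrating metric, and the usual cancellation in the modulated energy fails. We therefore use two functions, one for coercivity and one for the dissipation. Their difference is of lower order.

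Third, we transport the modulated energy along the flow by a connection. This incorporates the rotation invariance that was used in \cite{LL,Liu} through commutators and wedge products. When the connection makes $Q_*$ parallel, the same inequality yields Theorem \ref{thm2} by a weak--strong argument, in the spirit of \cite{Las}. No weak form of the limit equation is needed.

Section \ref{sec prelim} constructs the calibration and the modulated energy. Section \ref{sec uniform} contains the uniform estimates, and Section \ref{sec layer} computes limits in the layer. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec proof1} and \ref{sec bulk}. The initial data are constructed in Appendix \ref{app data}, and the profile in Appendix \ref{app profile}.

\section{Preliminaries}\label{sec prelim}

\subsection{Notation and conventions}
Unless stated otherwise, $C$ and $c$ are positive constants which may depend on $\kappa$, $c_1$ and the limiting objects, but not on $\e\in(0,1)$ or $t$. We write $M:M'=\tr(M^{\mathsf T}M')$, $[M,M']=MM'-M'M$ and $\p_0=\p_t$. Repeated indices are summed from $1$ to $3$. A prime on a function defined on $\QQ$ denotes its gradient. We omit $dx$ and $d\Hs$ when no confusion can arise. The potential satisfies
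\begin{equation}\label{Fbounds}
F(Q)\geq c\dist^2(Q,\{0\}\cup\NN),\qquad |Q|^4\leq C(1+F(Q)),
\end{equation}
and the first inequality can be reversed on bounded sets.

The operator $\mathcal L$ is strongly elliptic, $F$ is convex up to a quadratic term, and $F'$ is cubic. By the standard theory of gradient flows, \eqref{flow} has a unique solution in $H^1(0,T;L^2)\cap L^2(0,T;H^2\cap H_0^1)$, and $A_\e$ decreases along it. Under \eqref{data} we therefore have, for all $t$,
\begin{equation}\label{Fsmall}
\int_\O F(Q_\e)\leq C\e,\qquad\text{and hence}\qquad\|Q_\e\|_{L^4(\O)}\leq C .
\end{equation}

On $\QQ$ we use the coordinates
\[
u=-3Q_{33},\qquad \bv=(Q_{11}-Q_{22},\,2Q_{12}),\qquad \bp=(Q_{13},Q_{23}),
\]
and we put $v=|\bv|$ and $p=|\bp|$. Then $|Q|^2=\frac16u^2+\frac12v^2+2p^2$. If $\bp=0$, then $F(Q)=f(u,v)$, where
\begin{equation}\label{f}
f(u,v)=\tfrac1{48}(u^2+2u-3v^2)^2+\tfrac14v^2(1-u)^2 .
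\end{equation}
System \eqref{ode} reads $\gamma\su''=6f_u$, $\sv''=2f_v$. The fronts \eqref{Gamma} with $\nu=\be_3$, together with their end points, form the compact set
\[
\MM=\big\{(u,\bv,\bp)=(\su(z),\sv(z)e^{i\phi},0)\ \big|\ z\in[-\infty,\infty],\ \phi\in\R\big\}.
\]
We denote by $J$ the generator of the rotations about $\be_3$.

\subsection{The transition profile}
In the sector $\mathsf C=\{v\geq0,\ u+v\geq0\}$ the function $f$ vanishes only at $(0,0)$ and $(1,1)$, and both zeros are non-degenerate. Let $(\bar u,\bar v)$ be the point of $[0,1]^2$ nearest to $(u,v)$, and let $a_0(s)=s^+(1-s)^+$.

\begin{lemma}\label{lem profile}
Let $\gamma\in[1,2]$. Up to translation, \eqref{ode} has a unique solution whose components increase strictly from $0$ to $1$. It converges exponentially at $\pm\infty$, together with its derivative, and $\frac\gamma{12}\su'^2+\frac14\sv'^2=f(\su,\sv)$. Define continuous functions $a,b$ on $\R$ by
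\[
a(\su(z))=\gamma\su'(z),\qquad b(\sv(z))=\sv'(z),\qquad a=b=0\ \text{ outside }(0,1),
\]
and put
\[
S_0(u,v)=f(u,v)-\frac{a(u)^2}{12\gamma}-\frac{b(v)^2}4 .
\]
\begin{enumerate}
\item[(i)] On $[0,1]^2$ we have $S_0\geq0$, with equality exactly on the closure of the orbit. Moreover $0\leq a,b\leq3a_0$.
\item[(ii)] On $\mathsf C$ we have $S_0(u,v)\geq S_0(\bar u,\bar v)+c|(u,v)-(\bar u,\bar v)|^2$, with $c$ absolute.
\item[(iii)] If $\gamma=1$, then $a=b=a_0$ and $S_0\geq\frac18(u+v)(u-v)^2$ on $[0,1]^2$. As $\gamma\to1$,
\[
\sup_{s<1}\frac{|a(s)-a_0(s)|+|b(s)-a_0(s)|}{1-s}\to0 .
\]
\end{enumerate}
\end{lemma}

The existence and monotonicity of the profile are known, see \cite{WW} and the references there. A full proof of the lemma is given in Appendix \ref{app profile}.

\subsection{A calibration of the biaxial layer}
We equip $\QQ$ with the quadratic form
\begin{equation}\label{g}
g(Q)=|Q|^2+\kappa Q_{33}^2+\tfrac9{10}\kappa p^2=\tfrac\gamma6u^2+\tfrac12v^2+2\beta p^2,\qquad\beta=1+\tfrac9{20}\kappa,
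\end{equation}
and write $g(\cdot,\cdot)$ for its bilinear form. With $1$ in place of $\frac9{10}$, the quantity $\frac12g(\p_3Q)$ would equal $W(\nabla Q)$ for fields depending only on $x_3$. The remaining tenth is kept to absorb tangential derivatives. Put
\begin{equation}\label{hats}
\begin{gathered}
\zeta=\frac{u+v}4,\qquad \varrho=\sqrt{\zeta^2+p^2},\qquad \tau=\frac12\Big(1-\frac\zeta\varrho\Big)\in[0,1],\\
\hat u=u+6\varrho\tau,\qquad \hat v=v+2\varrho\tau,
\end{gathered}
\end{equation}
with $\tau=0$ if $\varrho=0$. The number $\tau$ measures the tilt: for $Q=Q[n]$ one finds $\varrho=\frac12$, $\tau=n_3^2$ and $\hat u=\hat v=1$.

Fix a smooth function $\sw$ on $[0,\infty)$ such that
\begin{equation}\label{w}
\begin{aligned}
&\sw(\varrho)=4\varrho^2\ \text{ on }[0,\tfrac1{100}],&&\sw'\geq0\ \text{ on }[0,\tfrac15],\\
&\sw'\geq-\tfrac1{50}\ \text{ on }[\tfrac15,\tfrac3{10}],&&\sw=0\ \text{ on }[\tfrac3{10},\infty).
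\end{aligned}
\end{equation}
With $\varphi_1(s)=\frac16\int_0^sa$ and $\varphi_2(s)=\frac12\int_0^sb$, we define
\begin{equation}\label{Phipsi}
\Phi=\varphi_1(\hat u)+\varphi_2(\hat v)-\kappa\,\sw(\varrho)\tau,\qquad \psi=\gamma^{-1}\varphi_1(\hat u)+\varphi_2(\hat v).
\end{equation}
These bounded functions are $C^1$ functions of $u$ and of the two norms $v=|\bv|$ and $\varrho=|(\zeta,\bp)|$. We define $\Phi'$ and $\psi'$ at every point by the chain rule, with the convention that the gradient of a norm is zero where that norm vanishes. The gradient of a Sobolev function vanishes a.e.\ on its zero set. Hence the usual chain rule holds a.e.\ for the composition of $\Phi$ or $\psi$ with any $H^1$ map. Finally define $X(Q)\in\QQ$ and $S(Q)\in\R$ by
\[
g(X,M)=\Phi':M\quad\text{for all }M\in\QQ,\qquad S=F-\tfrac12g(X).
\]

\begin{prop}\label{prop cal}
If $\kappa>0$ is smaller than an absolute constant, the following hold.
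\begin{enumerate}
\item[(i)] $\Phi(0)=\psi(0)=0$, and $\Phi=\sigma$, $\psi=m$ on $\NN$. Moreover
\[
(1+|Q|)(|\Phi'|+|\psi'|)\leq C\sqrt F,
\]
and $\Phi'$ is continuous at each point of $\MM\cup\NN$.
\item[(ii)] $S\geq0$ on $\QQ$. On $\MM$ we have $S=0$ and $X(\Gamma)=\p_z\Gamma$. For each neighborhood $\mathcal U$ of $\MM$ we have $F\leq C_{\mathcal U}S$ outside $\mathcal U$.
\item[(iii)] $|\psi'-X|\leq C\sqrt S$, $\ |[X,Q]|\leq C|Q|\sqrt S$, and $X:[J,Q]=0$.
\item[(iv)] $c\,|Q|\sqrt F\leq X:Q+C|Q|\sqrt S$.
\end{enumerate}
\end{prop}

\begin{proof}
Below, $f,S_0,a,b$ are evaluated at $(\hat u,\hat v)$, and $\ell=\frac12(a+b)$. In Steps 1--3 all constants are absolute.

\emph{Step 1: reduction to diagonal matrices.}
Since $\hat v\geq0$ and $\hat u+\hat v=4\varrho$, we have $(\hat u,\hat v)\in\mathsf C$. After a rotation about $\be_3$ we may assume $Q_{12}=0$ and $Q_{11}\geq Q_{22}$. Then
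\[
\det Q=Q_{11}Q_{22}Q_{33}-Q_{22}Q_{13}^2-Q_{11}Q_{23}^2\leq Q_{22}(Q_{11}Q_{33}-p^2).
\]
The right side is the determinant of the matrix obtained by replacing $\bp$ with $(p,0)$. As $\zeta=\frac12(Q_{11}-Q_{33})$, that matrix has the eigenvalues $Q_{11}+2\varrho\tau$, $Q_{22}$ and $Q_{33}-2\varrho\tau$. It is therefore conjugate to the diagonal matrix with coordinates $(\hat u,\hat v)$. Since $\tr Q^3=3\det Q$, we get
\begin{equation}\label{Ff}
|Q|^2=\tfrac16\hat u^2+\tfrac12\hat v^2,\qquad F(Q)\geq f(\hat u,\hat v).
\end{equation}
Lemma \ref{lem profile} gives $S_0\geq0$ on $\mathsf C$, and $f\geq c\varrho^2$ when $\varrho\leq\frac3{10}$. Hence
\begin{equation}\label{lbound}
\ell+|\sw'(\varrho)|+|\sw(\varrho)|/\varrho\leq C\min(1,\sqrt f).
\end{equation}

\emph{Step 2: the effect of the tilt.}
Let $\varrho>0$. Regarding $\Phi$ as a function of $(u,v,p)$, we have
\[
g(X)\leq\tfrac6\gamma\Phi_u^2+2\Phi_v^2+\tfrac1{2\beta}\Phi_p^2,
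\]
with equality if $v>0$. Put $\varphi=\varphi_1(\hat u)+\varphi_2(\hat v)$ and $Y=\sw(\varrho)\tau$. From $2\varrho\tau=\varrho-\zeta$ we compute
\begin{equation}\label{phider}
\varphi_u=\frac a6-\frac{\ell\tau}2,\qquad\varphi_v=\frac b2-\frac{\ell\tau}2,\qquad\varphi_p=2\ell\sqrt{\tau(1-\tau)} .
\end{equation}
Thus $6\varphi_u^2+2\varphi_v^2+\frac12\varphi_p^2=\frac16a^2+\frac12b^2$. Since $1-\gamma^{-1}=\frac23\kappa+O(\kappa^2)$ and $1-\beta^{-1}=\frac9{20}\kappa+O(\kappa^2)$, it follows that
\[
\tfrac6\gamma\varphi_u^2+2\varphi_v^2+\tfrac1{2\beta}\varphi_p^2=\frac{a^2}{6\gamma}+\frac{b^2}2-\kappa\tau\ell\Big(\tau\ell+\frac9{10}(1-\tau)\ell-\frac23a\Big)+O(\kappa^2\tau f).
\]
Next, $Y_u=Y_v=\frac14\p_\zeta Y$, and \eqref{lbound} gives
\begin{equation}\label{Yder}
|Y_u|+|Y_v|\leq C\tau\sqrt f,\qquad|Y_p|\leq C\sqrt{\tau f}.
\end{equation}
Since $\tau$ is homogeneous of degree zero in $(\zeta,p)$,
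\[
6\varphi_uY_u+2\varphi_vY_v+\tfrac12\varphi_pY_p=\frac\ell2\Big(\frac\zeta\varrho\,\p_\zeta Y+\frac p\varrho\,\p_pY\Big)=\frac\ell2\sw'(\varrho)\tau .
\]
Combining these formulas for $\Phi=\varphi-\kappa Y$, we obtain
\begin{equation}\label{Slower}
S\geq(F-f)+S_0+\frac\kappa2\tau\ell\,\mathsf M-C\kappa^2\tau f,\qquad \mathsf M:=\frac9{10}\ell-\frac23a+\sw'(\varrho).
\end{equation}

\emph{Step 3: a dichotomy.}
We claim that there is $\theta>0$ such that, for small $\kappa$, at every point of $\mathsf C$
\begin{equation}\label{dich}
S_0\geq\theta f\qquad\text{or}\qquad\ell\,\mathsf M\geq cf .
\end{equation}
Suppose $S_0<\theta f$ with $\theta\leq\frac12$. Then $\ell\geq c\sqrt f$, so $(\hat u,\hat v)$ lies in a fixed bounded set. It remains to show that $\mathsf M\geq c\sqrt f$.

If $\varrho\leq\frac1{100}$, then $\frac23a\leq2\hat u^+\leq8\varrho=\sw'(\varrho)$, and so $\mathsf M\geq\frac9{10}\ell$.

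If $\varrho\geq\frac1{100}$, then $\sqrt f$ is comparable to $|(\hat u,\hat v)-(1,1)|$. By Lemma \ref{lem profile}(iii), $a$ and $b$ differ from $a_0(\hat u)$ and $a_0(\hat v)$ by $o(1)\sqrt f$ as $\kappa\to0$. For small $\kappa$, depending on $\theta$, the function $S_0$ belonging to $\gamma=1$ is therefore at most $2\theta f$ at $(\hat u,\hat v)$. By Lemma \ref{lem profile}(ii) and (iii) there is $s\in[0,1]$ with $|(\hat u,\hat v)-(s,s)|\leq C\sqrt{\theta f}$. Since $a_0$ and $\sw'$ are Lipschitz,
\[
|\ell-s(1-s)|+\big|\mathsf M-\tfrac7{30}s(1-s)-\sw'(\tfrac s2)\big|\leq C\sqrt{\theta f}.
\]
By \eqref{w}, $\frac7{30}s(1-s)+\sw'(\frac s2)\geq\frac1{10}s(1-s)$. Hence $\mathsf M\geq\frac1{10}\ell-C\sqrt{\theta f}\geq c\sqrt f$ if $\theta$ is small. This proves \eqref{dich}.

As $|\ell\,\mathsf M|\leq Cf$, both alternatives in \eqref{dich} turn \eqref{Slower}, for small $\kappa$, into
\begin{equation}\label{Sfinal}
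S\geq(F-f)+\tfrac14S_0+c\kappa\tau f .
\end{equation}
If $\varrho=0$, then $\hat u=-\hat v$ and $a=0$. Here $\Phi'=\frac b2(v-\zeta)'$, so $g(X)\leq\frac38b^2$ and \eqref{Sfinal} holds again. Lemma \ref{lem profile}(ii) and the boundedness of $b$ give $S_0\geq cf$ at such points, and so $S\geq cF$ there.

\emph{Step 4: conclusion.}
Assertion (i) follows from \eqref{constants}, \eqref{Fbounds} and \eqref{Ff}--\eqref{Yder}. For the continuity, note that $v>0$ and $\varrho>0$ on $\MM\setminus\{0\}$, and that $\Phi'$ tends to zero at the zeros of $F$.

On $\MM$ we have $\tau=0$, and \eqref{phider} gives $X(\Gamma)=\p_z\Gamma$ and $S=0$. Suppose that $S/F\to0$ along a sequence. By \eqref{Sfinal} we get $f/F\to1$, $S_0/f\to0$ and $\tau\to0$. The sequence is then bounded, and by \eqref{hats} and Lemma \ref{lem profile} its limit points lie in $\MM$. This proves (ii).

The identity $X:[J,Q]=0$ holds because the $\bv$- and $\bp$-components of $X$ are parallel to those of $Q$. The inequalities in (iii) and (iv) are trivial where $S\geq cF$, so we may assume $\varrho>0$ and $S_0\leq\frac12f$. Let $X_0$ have the coordinates $(a/\gamma,\,b\,\bv/v,\,0)$, with $\bv/v=0$ if $v=0$. By \eqref{phider}, \eqref{Yder} and \eqref{Sfinal},
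\[
|X-X_0|+|\psi'-X_0|\leq C\sqrt{\tau f}\leq C\sqrt S .
\]
Also $|[X_0,Q]|\leq C\ell p\leq C|Q|\sqrt{\tau f}$. This proves (iii). Finally,
\[
X_0:Q=\frac{ua}{6\gamma}+\frac{vb}2\geq c(\hat ua+\hat vb)-C|Q|\tau\sqrt f ,
\]
and $\ell\geq c\sqrt f$. Near $(1,1)$ we have $\hat ua+\hat vb\geq\ell$. Away from $(1,1)$ we have $\hat ua+\hat vb\geq\frac13(a^2+b^2)\geq cf$ and $f\geq c|Q|^2$. In both cases $\hat ua+\hat vb\geq c|Q|\sqrt f$. Since $F\leq f+S$, this proves (iv).
\end{proof}

We put $\Theta=\lambda\psi-\Phi$. This function vanishes on $\{0\}\cup\NN$, because $\lambda m=\sigma$. By (i) and \eqref{Fbounds},
\begin{equation}\label{quadr}
|\psi|\leq C|Q|^2,\qquad|\psi-m|\leq C\dist^2(Q,\NN),\qquad|\Theta|\leq CF .
\end{equation}

\subsection{The modulated energy}
By a \emph{connection} we mean the following data, all smooth in $(x,t)$:
\begin{itemize}
\item a unit vector field $\nu_*$ on a tubular neighborhood $\{|d|\leq\delta_1\}$ of the interface, with $\nu_*=\nu$ on $I_t$;
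\item antisymmetric matrix fields $\omega_0,\dots,\omega_3$ on $\overline\O\times[0,T]$, with $\p_j\nu_*=\omega_j\nu_*$ for $|d|\leq\delta_1$ and $0\leq j\leq3$.
\end{itemize}
The \emph{basic connection} is $\nu_*=\nu$ and $\omega_j=\p_j\nu\otimes\nu-\nu\otimes\p_j\nu$, cut off away from the interface. Given a connection, we write
\[
\no_jQ=\p_jQ-[\omega_j,Q],\qquad\sN=\nu_j\no_jQ,\qquad\sT_j=\no_jQ-\nu_j\sN .
\]
From now on $g,\Phi,\psi,\Theta,X$ and $S$ are evaluated in an orthonormal frame whose third vector is $\nu_*$. By rotation invariance the choice of frame does not matter, and $\p_j\big(\Phi(Q)\big)=\Phi':\no_jQ$. The same holds for $\psi$. For $M\in\QQ$ we put
\[
q(M)=\nu_*\cdot M\nu_*,\qquad\bp(M)=M\nu_*-q(M)\nu_* .
\]

Let $\delta\leq\delta_1/2$ be a small number, fixed in Lemma \ref{lem coercive}. Let $\chi=\chi(d)\in[0,1]$ be a smooth cut-off which equals $1$ for $|d|\leq\delta$ and is supported in $|d|<2\delta$. Let $\eta=\exp(d^2/(d^2-\delta^2))$ for $|d|<\delta$ and $\eta=0$ elsewhere, so that
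\[
d^2/\delta^2\leq1-\eta\leq Cd^2\qquad\text{for }|d|\leq\delta .
\]
We put $\bxi=\eta\nu$ and
\[
\Pi=q(\sN)\,\bp(\sT_j)\cdot\be_j-q(\sT_j)\,\bp(\sN)\cdot\be_j,\qquad\widetilde W=W(\no Q)-\kappa\chi\Pi .
\]
The modulated energy is
\begin{equation}\label{E}
E_\e[Q]=\int_\O r_\e,\qquad r_\e=\widetilde W+\frac1{\e^2}F(Q)-\frac\eta\e\,\Phi'(Q):\sN .
\end{equation}
Its dependence on $t$ is suppressed.

\begin{lemma}\label{lem coercive}
Let $\kappa>0$ be smaller than an absolute constant, and let $\delta$ be small. For $|d|\leq\delta$,
\begin{equation}\label{coer1}
|\sT|^2+|\bp(\sN)|^2+\Big|\sN-\frac X\e\Big|^2+\frac S{\e^2}+d^2\Big(|\sN|^2+\frac F{\e^2}\Big)\leq Cr_\e .
\end{equation}
For $|d|\geq\delta$,
\begin{equation}\label{coer2}
|\no Q|^2+\e^{-2}F\leq Cr_\e .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\Pi|\leq C|\no Q|^2$ with $C$ absolute, \eqref{coer2} holds for small $\kappa$.

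Let $|d|\leq\delta$. Write $\nu=\nu_*+d\,\mathbf h$ with $\mathbf h$ smooth, so that $2\mathbf h\cdot\nu_*=-d|\mathbf h|^2$. With $\mathbf T=\sT_j\be_j$ we have
\begin{gather*}
(\no_jQ)\be_j=q(\sN)\nu_*+\bp(\sN)+d\,\sN\mathbf h+\mathbf T,\\
\nu_*\cdot\sN\mathbf h=\bp(\sN)\cdot\mathbf h-\tfrac d2|\mathbf h|^2q(\sN),\qquad
\nu_*\cdot\mathbf T=\bp(\sT_j)\cdot\be_j-d\,h_jq(\sT_j).
\end{gather*}
When the first line is squared, the term $q(\sN)\,\bp(\sT_j)\cdot\be_j$ is cancelled by $\Pi$. We find $\widetilde W=\frac12g(\sN)+Z$, where
\[
2Z=|\sT|^2+\kappa\Big(|\bp(\sN)+\mathbf T|^2-\tfrac9{10}|\bp(\sN)|^2+2q(\sT_j)\,\bp(\sN)\cdot\be_j\Big)+Z_1 .
\]
Each term of $Z_1$ is a smooth coefficient times a component of $d\,\sN$ times a component of $(\sT,\bp(\sN),d\,\sN)$. In particular,
\begin{equation}\label{Zform}
Z\text{ is a quadratic form in }(\sT,\bp(\sN),d\,\sN)\text{ with smooth coefficients.}
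\end{equation}
For small $\kappa$ we have $2Z-Z_1\geq\frac12|\sT|^2+\frac\kappa{20}|\bp(\sN)|^2$. Hence
\[
Z\geq c\big(|\sT|^2+|\bp(\sN)|^2\big)-C_0d^2|\sN|^2,
\]
with $C_0$ independent of $\delta$. Completing the square gives
\begin{equation}\label{squares}
r_\e=\eta\Big(\frac12g\Big(\sN-\frac X\e\Big)+\frac S{\e^2}\Big)+(1-\eta)\Big(\frac12g(\sN)+\frac F{\e^2}\Big)+Z .
\end{equation}
If $4C_0\delta^2\leq1$, half of the second term absorbs the negative part of $Z$. Where $\eta\leq\frac12$, the other half controls $|\sN-X/\e|^2+S/\e^2$, since $|X|^2+S\leq CF$. This proves \eqref{coer1}.
\end{proof}

We now fix $\kappa_0$ so that Proposition \ref{prop cal} and Lemma \ref{lem coercive} hold for $0<\kappa\leq\kappa_0$.

Next we relate $E_\e$ to $A_\e$. For the fields $q=q(Q)$ and $\bp=\bp(Q)=(p_1,p_2,p_3)$ we have $\p_jq=q(\no_jQ)$ and $\p_j\bp=\bp(\no_jQ)+\omega_j\bp$. Put
\[
\Pi_0=\nu_j(\p_jq\,\p_kp_k-\p_kq\,\p_jp_k),\qquad L_0=q\big(\p_k(\chi\nu_j)\p_jp_k-\p_j(\chi\nu_j)\p_kp_k\big).
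\]
Then $\Pi_0-\Pi$ is bilinear in $(\bp(Q),\no Q)$, and for smooth $Q$
\begin{equation}\label{null}
\chi\Pi_0-L_0=\div\big(\chi q\,(\nu\div\bp-\p_\nu\bp)\big).
\end{equation}
Define
\begin{equation}\label{L}
L=W(\nabla Q)-W(\no Q)-\kappa\chi(\Pi_0-\Pi)+\kappa L_0,
\end{equation}
so that
\begin{equation}\label{WL}
W(\nabla Q)=\widetilde W+L+\kappa(\chi\Pi_0-L_0).
\end{equation}
The function $L$ is the sum of a bilinear form in $(Q,\no Q)$ and a quadratic form in $Q$, with smooth coefficients. We say that a functional is \emph{of lower order} if it has the form $\int_\O\tilde L+\e^{-1}\int_\O\tilde c\,\Theta(Q)$, where $\tilde L$ is of the same type as $L$ and $\tilde c$ is smooth and supported in $\{|d|\leq\delta\}$.

By \eqref{null}, \eqref{WL} and the identity $\int\Phi\div\bxi=-\int\eta\,\Phi':\sN$, every $Q\in H^1_0(\O;\QQ)$ satisfies
\begin{equation}\label{H}
H_\e[Q]:=A_\e(Q)+\frac\lambda\e\int_\O\psi(Q)\div\bxi=E_\e[Q]+G_\e[Q],
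\end{equation}
where
\[
G_\e[Q]=\int_\O L+\frac1\e\int_\O\Theta(Q)\div\bxi
\]
is of lower order. Since $\int_{\O_t^+}\div\bxi=-\Hs(I_t)$, the bounds \eqref{quadr} give
\begin{equation}\label{HA}
\Big|H_\e[Q]-A_\e(Q)+\frac\sigma\e\Hs(I_t)\Big|\leq\frac C\e\,\mathcal P_t(Q).
\end{equation}

\begin{lemma}\label{lem lower}
If $Q\in H^1_0(\O;\QQ)$ and $\int_\O F(Q)\leq C\e$, then
\begin{equation}\label{BV}
\int_\O\Big(\frac1\e\sqrt{F(Q)}+(1+|Q|)|\nabla Q|\Big)\leq C\big(1+\sqrt{E_\e[Q]}\big).
\end{equation}
Every functional of lower order obeys the same bound.
\end{lemma}

\begin{proof}
By Proposition \ref{prop cal}(iv) and \eqref{coer1},
\[
c\,\e^{-1}\sqrt F\leq\sN:\frac Q{|Q|}+C\sqrt{r_\e}=\p_\nu|Q|+C\sqrt{r_\e}
\]
where $|d|\leq\delta$ and $Q\neq0$. The inequality between the outer terms also holds a.e.\ on $\{Q=0\}$. We multiply it by $\eta$ and integrate by parts. Since $(1-\eta)\e^{-1}\sqrt F\leq C\sqrt{r_\e}$ in $\O$, and $Q$ is bounded in $L^4$, this bounds the first term of \eqref{BV}. For the second, Lemma \ref{lem coercive} and Proposition \ref{prop cal}(i) give
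\[
(1+|Q|)|\no Q|\leq C(1+|Q|)\sqrt{r_\e}+C\e^{-1}\sqrt F .
\]
The last assertion follows from \eqref{BV} and $|\Theta|\leq CF$.
\end{proof}

\section{Uniform estimates of solutions}\label{sec uniform}

In this section the connection is arbitrary. Put $V=-\p_td$ and $\bB=\chi V\nu$, and define
\[
\DD Q=\no_0Q+B_j\no_jQ .
\]
For $|d|\leq\delta$ we have
\begin{equation}\label{geom}
\p_\nu V=0,\qquad(\p_t+\bB\cdot\nabla)d=0,\qquad(\p_t+\bB\cdot\nabla)\nu=-\nabla V .
\end{equation}
In particular the flow of $\bB$ carries $\O_t^\pm$ to $\O_s^\pm$.

Given a field $Q$ at time $t$, let $Q^s$ be the solution of $\DD Q^s=0$ with $Q^t=Q$. It is obtained by moving $Q$ with the flow of $\bB$ and conjugating it by smooth rotations. Near the interface these rotations carry $\nu_*$ at time $t$ to $\nu_*$ at time $s$. For a time-dependent functional $\mathcal F$ we define its \emph{transport derivative} by
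\[
\dot{\mathcal F}[Q]=\frac d{ds}\Big|_{s=t}\mathcal F[Q^s].
\]
Commuting derivatives gives
\begin{equation}\label{commute}
\DD\no_jQ^s=-\p_jB_k\,\no_kQ^s+[K_j,Q^s],
\end{equation}
where the $K_j$ are smooth antisymmetric matrices formed from the curvature of $\omega$.

\begin{lemma}\label{lem transport}
The transport derivative of a functional of lower order is of lower order. Moreover,
\begin{equation}\label{Edot}
|\dot E_\e[Q]|\leq CE_\e[Q]+C\sum_{j=1}^3\int_\O|[K_j,Q]|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Along the trajectories of $\bB$ the quantities $F$ and $\eta$ are constant. For $|d|\leq\delta$ so are $d$, $\Theta$ and $S$, while $\DD X=0$ and $g$ is preserved by the rotations. The first assertion follows from this and \eqref{commute}.

To prove \eqref{Edot}, we differentiate $r_\e$ along trajectories. The Jacobian contributes only $r_\e\div\bB$. In the region $|d|\geq\delta$ the required bound follows from \eqref{commute} and \eqref{coer2}. For $|d|\leq\delta$ we have $\p_jB_k=V\p_j\nu_k+\nu_k\p_jV$, and \eqref{geom} and \eqref{commute} give
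\begin{align*}
\DD\sN&=-\p_jV\,\sT_j+\nu_j[K_j,Q],\\
\DD\sT_j&=-V\p_j\nu_k\,\sT_k-\nu_j\DD\sN+[K_j,Q].
\end{align*}
The large quantity $\sN$ does not occur on the right. Thus $|\DD\sN|+|\DD\sT|\leq C(|\sT|+\sum_j|[K_j,Q]|)$, and also $\DD\bp(\sN)=\bp(\DD\sN)$, where $\DD$ acts on vectors through $\p_j-\omega_j$. We now differentiate \eqref{squares}, using \eqref{Zform} and $(1-\eta)|\sN|\leq C|d||\sN|$. By \eqref{coer1}, every term is bounded by $C(r_\e+\sum_j|[K_j,Q]|^2)$.
\end{proof}

\begin{prop}\label{prop ineq}
Assume \eqref{mcf}, and let $Q=Q_\e$ solve \eqref{flow}. Then $E_\e+G_\e$ is absolutely continuous along the solution, and for a.e.\ $t$
\begin{equation}\label{main ineq}
\begin{split}
\frac d{dt}(E_\e+G_\e)+\frac34\int_\O|\DD Q|^2&+\int_\O\DD Q:[\omega_0,Q]\\
&\leq\dot G_\e+CE_\e+C\sum_{j=1}^3\int_\O|[K_j,Q]|^2 .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
At time $t$ we have $\p_tQ=\DD Q+\p_sQ^s|_{s=t}$. The $L^2$-gradient of $A_\e$ at $Q$ is $-\p_tQ$. Applying the chain rule to the two terms in the definition of $H_\e$, we get
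\[
\frac d{dt}H_\e=\dot H_\e+\int_\O\DD Q:\Big(-\p_tQ+\frac\lambda\e(\div\bxi)\psi'\Big).
\]
By \eqref{H}, $\dot H_\e=\dot E_\e+\dot G_\e$. Moreover $-\p_tQ=-\DD Q-[\omega_0,Q]+\chi V\sN$. In view of \eqref{Edot} and Young's inequality, it suffices to show that
\[
\Big|\chi V\sN+\frac\lambda\e(\div\bxi)\psi'\Big|\leq C\sqrt{r_\e}.
\]
For $|d|\geq\delta$ this follows from \eqref{coer2}. For $|d|\leq\delta$, the law \eqref{mcf} gives $\lambda\div\bxi=-V+O(d)$. The left side is then at most
\[
C\Big|\sN-\frac X\e\Big|+\frac C\e|X-\psi'|+\frac C\e|d|\sqrt F .
\]
We conclude by Proposition \ref{prop cal}(iii) and \eqref{coer1}.
\end{proof}

\begin{theorem}\label{thm uniform}
Assume \eqref{mcf} and \eqref{data}. Then, for any connection,
\begin{equation}\label{uniform}
\sup_{t\in[0,T]}\big(E_\e[Q_\e]+|H_\e[Q_\e]|\big)+\int_0^T\!\!\int_\O|\DD Q_\e|^2\leq C\Lambda_\e .
\end{equation}
\end{theorem}

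\begin{proof}
By \eqref{Fsmall} and Lemmas \ref{lem lower} and \ref{lem transport}, we have $|G_\e|+|\dot G_\e|\leq C(1+\sqrt{E_\e})$. Hence $E_\e\leq2H_\e+C$ and $|H_\e|\leq2E_\e+C$. Since $Q_\e$ is bounded in $L^2$, \eqref{main ineq} gives
\[
\frac d{dt}H_\e+\frac12\int_\O|\DD Q_\e|^2\leq C(1+E_\e)\leq C(C+H_\e).
\]
At $t=0$ we have $H_\e\leq C\Lambda_\e$, by \eqref{data} and \eqref{HA}. Gr\"onwall's inequality yields \eqref{uniform}.
\end{proof}

\section{Limits in the transition layer}\label{sec layer}

In this section the time $t$ and the connection are fixed, and we often drop the index $t$. We call $Q$ \emph{admissible} if $Q=0$ in $\O^-$, $Q=Q[n]\in H^1(\O^+;\NN)$, and $n\cdot\nu=0$ a.e.\ on $I$. Transport preserves admissibility. For admissible $Q$ we put
\begin{equation}\label{G0}
G_0[Q]=\int_{\O^+}L+\int_I\big(\mu\,Q:\nabla^2d+c_*\Delta d\big),
\end{equation}
where $c_*$ is a constant depending only on $\kappa$. It is determined in the proof below, and its value plays no role.

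\begin{prop}\label{prop layer}
Let $\e_k\downarrow0$, and let $Q_k\in H_0^1(\O;\QQ)$ satisfy
\begin{equation}\label{hyp layer}
\frac1{\e_k}\int_\O F(Q_k)+E_{\e_k}[Q_k]\leq C .
\end{equation}
Assume that $Q_k\to Q$ in $L^2(\O)$, where $Q=0$ in $\O^-$ and $Q\in\NN$ in $\O^+$. Then $Q$ is admissible, \eqref{layer} holds with $Q_k$ in place of $Q_{\e_k}$, and
\begin{gather}
\int_{\O^+}|\no Q|^2\leq C\liminf_{k\to\infty}E_{\e_k}[Q_k],\label{lsc}\\
G_{\e_k}[Q_k]\to G_0[Q],\qquad\dot G_{\e_k}[Q_k]\to\dot G_0[Q].\label{Gconv}
\end{gather}
\end{prop}

\begin{proof}
Write $r_k$ for the density \eqref{E} of $Q_k$.

\emph{Step 1: the bulk.}
By Lemma \ref{lem coercive}, $Q_k$ is bounded in $H^1$ away from $I$, so it converges weakly in $H^1$ there. By Proposition \ref{prop cal}(iii) and Lemma \ref{lem coercive},
\[
|[\no_jQ_k,Q_k]|\leq C|Q_k|\sqrt{r_k}\qquad\text{in }\O .
\]
We divide by $1+|Q_k|$ and pass to the weak limit on compact subsets of $\O^+$. The limit $\no_jQ$ is tangent to $\NN$, so $|[\no_jQ,Q]|=|\no_jQ|$. This gives \eqref{lsc} and $Q\in H^1(\O^+)$.

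\emph{Step 2: concentration on the interface.}
Over a patch of $I$ choose a smooth rotation field $R$ with $R\be_3=\nu_*$ and $\p_\nu R=\nu_j\omega_jR$. Put $P_k=R^{\mathsf T}Q_kR$ and $P=R^{\mathsf T}QR$, so that $\p_\nu P_k=R^{\mathsf T}\sN R$. Let $\phi$ be a $C^1$ function supported over the patch in $\{|d|\leq\delta\}$.

Let $\alpha:\QQ\to\QQ$ be a Borel map of at most linear growth which is continuous at each point of $\MM\cup\NN$. Define
\[
\mathcal I_k(\alpha)=\int_\O\phi\,\alpha(P_k):\p_\nu P_k-\int_{\O^+}\phi\,\alpha(P):\p_\nu P .
\]
For any $s>0$, the contribution of $\{|d|>s\}$ tends to zero, by weak convergence of the gradients and strong convergence of $\alpha(P_k)$. On $\{|d|<s\}$, any term bounded by $(1+|P_k|)\sqrt{r_k}$ contributes $O(s^{1/4})$, because $P_k$ is bounded in $L^4$. Such terms are therefore negligible. We claim that
\begin{align}
\limsup_{k\to\infty}|\mathcal I_k(\alpha)|&\leq C\sup_\MM|\alpha|,\label{Ia}\\
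\mathcal I_k(\alpha)&\to0&&\text{if }\alpha(M)=h(M)[J,M],\ h\in C_c(\QQ),\label{Ib}\\
\mathcal I_k(\Xi')&\to\int_I\phi\,\big(\Xi(P)-\Xi(0)\big)&&\text{if }\Xi\in C^1_c(\QQ),\label{Ic}
\end{align}
where $P$ on $I$ denotes the trace from $\O^+$.

Indeed, by \eqref{coer1} we may replace $\p_\nu P_k$ by $X(P_k)/\e_k$ near $I$. Then \eqref{Ib} follows from $X:[J,P_k]=0$. For a neighborhood $\mathcal U$ of $\MM$, Proposition \ref{prop cal}(ii) gives
\[
\e_k^{-1}|\alpha(P_k)||X(P_k)|\leq C\e_k^{-1}\sqrt{F(P_k)}\,\sup_{\mathcal U}|\alpha|+C_{\mathcal U}(1+|P_k|)\sqrt{r_k}.
\]
Using \eqref{BV} and letting $\mathcal U$ shrink to $\MM$, we get \eqref{Ia}. For \eqref{Ic}, integrate by parts in $\O$, pass to the limit, and integrate back in $\O^+$.

Now take $\Xi\geq0$ supported away from $\MM$. Then \eqref{Ia} and \eqref{Ic} give $\Xi(P)=0$ a.e.\ on the patch. Countably many such $\Xi$ show that the trace of $P$ lies in $\MM\cap\NN$. This means that $n\cdot\nu=0$ on $I$, so $Q$ is admissible.

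\emph{Step 3: identification of the concentrated part.}
On $I$ let $\Gamma=R^{\mathsf T}\Gamma(\cdot,n,\nu)R$. We claim that
\begin{equation}\label{Ilimit}
\mathcal I_k(\alpha)\to\int_I\phi\int_\R\alpha(\Gamma):\p_z\Gamma\,dz .
\end{equation}
This holds for the maps in \eqref{Ib} and \eqref{Ic}. The right side is also bounded by $C\sup_\MM|\alpha|$. By \eqref{Ia}, it is enough to show that sums of such maps are dense in $C(\MM;\QQ)$.

After subtracting a constant map and approximating, we may assume that $\alpha$ vanishes near $0$. Write $\bv=ve^{i\vartheta}$, and regard $\alpha$ along $\MM$ as the one-form
\[
k_1\,du+k_2\,dv+k_3\,d\vartheta+\mathbf k_4\cdot d\bp .
\]
Since $\su$ and $\sv$ are strictly increasing, $k_1$ and $\mathbf k_4$ are continuous functions of $(u,\vartheta)$, and $k_2$ is a continuous function of $(v,\vartheta)$. We approximate them by smooth functions which vanish for $u\leq\su(z_0)$ and for $v\leq\sv(z_0)$ respectively, for some $z_0$. Let $\varsigma(v)$ be smooth, zero near $0$ and equal to $1$ for $v\geq\sv(z_0)$. Put
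\[
\Xi=\varsigma(v)\Big(\int_0^uk_1(s,\vartheta)\,ds+\mathbf k_4\cdot\bp\Big)+\int_0^vk_2(s,\vartheta)\,ds,
\]
and cut it off away from $\MM$. Along $\MM$, the form $d\Xi$ has the coefficients $k_1,k_2,\mathbf k_4$. What remains is a multiple of $d\vartheta$ which vanishes near $0$, and this is of the form $h(M)[J,M]$. This proves \eqref{Ilimit}.

Next let $h$ be bounded and continuous with $|h|\leq CF$. Put $\alpha=h\Phi'/(2F)$, with $\alpha=0$ where $F=0$. By Proposition \ref{prop cal}, $\alpha$ may be used in \eqref{Ilimit}, and $\alpha:X=h(1-S/F)$. Hence
\[
\big|\e_k^{-1}h(P_k)-\alpha(P_k):\p_\nu P_k\big|\leq C\big(\e_kr_k+\sqrt{F(P_k)\,r_k}\big),
\]
and the right side tends to zero in $L^1$. Since $\alpha(P)=0$ and $\alpha(\Gamma):\p_z\Gamma=h(\Gamma)$, we obtain
\begin{equation}\label{hlimit}
\frac1{\e_k}\int_\O\phi\,h(P_k)\to\int_I\phi\int_\R h(\Gamma)\,dz .
\end{equation}
For the data in \eqref{layer}, the function $\phi(x)h(R(x)MR(x)^{\mathsf T})$ is locally a uniform limit of finite sums of products $\phi_i(x)h_i(M)$, with $h_i$ supported in a fixed compact set away from the zeros of $F$. Away from $I$ we have $\e_k^{-1}\int F(Q_k)\leq C\e_k$. So \eqref{layer} follows from \eqref{hlimit}, \eqref{hyp layer} and a partition of unity.

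\emph{Step 4: the limit of $G_\e$.}
By \eqref{hlimit} and rotation invariance, $\e_k^{-1}\int\Theta(Q_k)\div\bxi$ tends to a constant multiple of $\int_I\Delta d$. The terms of $L$ which do not contain $\sN$ converge to their integrals over $\O^+$, because $\sT$ is bounded in $L^2$. To the terms containing $\sN$ we apply \eqref{Ilimit} with linear maps $\alpha$. They produce, in addition, the integral over $I\times\R$ of the bilinear part of $L$, evaluated at
\[
Q=\Gamma:=\Gamma(z,n,\nu),\qquad\no_jQ=\nu_j\p_z\Gamma .
\]

At these values $\bp(\Gamma)=\bp(\p_z\Gamma)=0$, so the last two terms of \eqref{L} vanish. Also $\p_z\Gamma:[\omega_j,\Gamma]=0$, since $\Gamma$ and $\p_z\Gamma$ commute. As $\Gamma\nu=-\frac\su3\nu$ and $\omega_j\nu=\p_j\nu_*$ on $I$, what remains is
\[
\kappa\,(\p_z\Gamma\,\nu)\cdot[\omega_j,\Gamma]\be_j=\frac\kappa3\su'\Big(\Gamma+\frac\su3\mathbb I\Big):\nabla\nu_* .
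\]
The symmetric matrix $\Gamma+\frac\su3\mathbb I$ annihilates $\nu$. So only tangential derivatives of $\nu_*$ occur, and we may replace $\nabla\nu_*$ by $\nabla^2d$. By \eqref{Gamma}, the result is $\frac\kappa3\su'\sv\,Q[n]:\nabla^2d$ plus an integrable function of $z$ times $\Delta d$. Integrating in $z$ proves the first limit in \eqref{Gconv}, and defines $c_*$.

Finally consider the transported fields $Q_k^s$. By \eqref{Edot} and Gr\"onwall's inequality they satisfy \eqref{hyp layer} at time $s$, uniformly in $s$. They converge to $Q^s$ in $L^2$. Hence $G_{\e_k}[Q_k^s]\to G_0[Q^s]$ for every $s$. By Lemmas \ref{lem transport} and \ref{lem lower}, these functions of $s$ have uniformly bounded second derivatives. Their first derivatives therefore converge too, which is the second limit in \eqref{Gconv}.
\end{proof}

\section{Proof of Theorem \ref{thm1}: Interface motion and anchoring}\label{sec proof1}

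We use the basic connection. To locate the phases we use a weighted error, as in \cite{FLS,Liu}. Let $\pi(Q)$ be a smooth non-decreasing function of $|Q|$ which equals $0$ for $|Q|\leq\frac14$ and $1$ for $|Q|\geq\frac12$. Then $\pi=1$ near $\NN$ and $|\pi'|\leq C\sqrt F$. Let $\vartheta$ be smooth, odd and non-decreasing, equal to the identity near $0$ and constant on $[\delta,\infty)$. Put
\[
y(t)=\int_\O\big(\1_{\O_t^+}-\pi(Q_\e)\big)\vartheta(d)=\int_\O\big|\1_{\O_t^+}-\pi(Q_\e)\big|\,|\vartheta(d)| .
\]
By \eqref{geom}, $\vartheta(d)$ is constant along the trajectories of $\bB$. By Lemma \ref{lem coercive}, $|\vartheta(d)|\sqrt F\leq C\e\sqrt{r_\e}$. Hence
\begin{align*}
y'&=-\int_\O\vartheta(d)\,\pi'(Q_\e):\DD Q_\e+\int_\O\big(\1_{\O_t^+}-\pi(Q_\e)\big)\vartheta(d)\div\bB\\
&\leq C\e\Big(E_\e+\int_\O|\DD Q_\e|^2\Big)+Cy .
\end{align*}
Since $y(0)\leq C\mathcal P_0(Q_\e^{in})$, Theorem \ref{thm uniform} gives $y\leq C\e\Lambda_\e$ on $[0,T]$. Splitting $\O$ at $|d|=\sqrt{\e\Lambda_\e}$, we get
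\[
\int_\O\big|\1_{\O_t^+}-\pi(Q_\e)\big|\leq C\sqrt{\e\Lambda_\e}.
\]
By \eqref{Fbounds}, $|Q|^2\leq C(\pi+F)$ and $\dist^2(Q,\NN)\leq C(1-\pi+F)$. With \eqref{Fsmall}, this yields $\mathcal P_t(Q_\e)\leq C\sqrt{\e\Lambda_\e}$. The bound on the energy in \eqref{rate} now follows from \eqref{HA} and \eqref{uniform}.

Let $\Lambda_\e=1$. By \eqref{BV} and \eqref{uniform}, $Q_\e$ is bounded in $L^\infty(0,T;W^{1,1})$, and
\[
\p_tQ_\e=\DD Q_\e-B_j\no_jQ_\e+[\omega_0,Q_\e]
\]
is bounded in $L^2(0,T;L^1)$. Since $W^{1,1}$ embeds compactly in $L^1$, Simon's theorem \cite[Corollary 4]{Sim} shows that the family is relatively compact in $C([0,T];L^1)$. By the $L^4$ bound it is relatively compact in $C([0,T];L^2)$.

Let $Q$ be the limit of a subsequence. By \eqref{rate}, $Q(t)=0$ in $\O_t^-$ and $Q(t)\in\NN$ in $\O_t^+$. Proposition \ref{prop layer} therefore applies at every time. It gives (b), (c) and the uniform $H^1$ bound in (a). Finally $\DD Q\in L^2(\O\times(0,T))$ by \eqref{uniform}, and together with the $H^1$ bound this controls $\p_tQ$ in the nematic region. \qed

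\section{Proof of Theorem \ref{thm2}: Oseen--Frank limit in the bulk}\label{sec bulk}

\subsection*{Step 1: the adapted connection}
Extend $Q_*=Q[n]$ smoothly across the interface, with values in $\NN$. Near the interface let $\nu_*$ be the normalized projection of $\nu$ onto $n^\perp$. By \eqref{limit2}, $\nu_*=\nu$ on $I_t$. Let $R$ be the rotation with columns $n$, $\nu_*\times n$, $\nu_*$, and put $\omega_j=(\p_jR)R^{\mathsf T}$. This does not depend on the sign of $n$.

In the interior of $\O_t^+$ take $\omega_j=\p_jn\otimes n-n\otimes\p_jn$, and in the interior of $\O_t^-$ take $\omega_j=0$. Join these choices by a partition of unity, keeping the first one in a neighborhood of the interface. We obtain a connection such that, in $\O_t^+$ and near $I_t$,
\begin{equation}\label{parallel}
\no_jQ_*=0\qquad\text{for }0\leq j\leq3 .
\end{equation}
Put $\bar Q=\1_{\O_t^+}Q_*$. By \eqref{parallel} and \eqref{commute}, $[K_j,\bar Q]=0$ and $[\omega_0,\bar Q]=\1_{\O_t^+}\p_tQ_*$.

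\subsection*{Step 2: the linear terms cancel}
For admissible $Q$ put $U=Q-Q_*$ in $\O_t^+$, and define
\[
\mathcal K[Q]=G_0[Q]-G_0[Q_*]+\int_{\O_t^+}\p_tQ_*:U .
\]
We claim that
\begin{equation}\label{Kest}
|\mathcal K[Q]|+|\dot{\mathcal K}[Q]|\leq C\|U\|_{L^2(\O_t^+)}\|U\|_{H^1(\O_t^+)} .
\end{equation}
Expanding \eqref{G0} about $Q_*$ and integrating by parts, we can write
\begin{equation}\label{Kform}
\mathcal K[Q]=\int_{\O_t^+}L(U,\no U)+\int_{\O_t^+}\mathsf f:U+\int_{I_t}\mathsf g:U,
\end{equation}
where $\mathsf f$ and $\mathsf g$ are $\QQ$-valued and smooth in $(x,t)$.

If $Q$ is smooth and admissible, the field in \eqref{null} has no flux through $I_t$. Indeed, its normal component is $q$ times the tangential divergence of $\bp$, and $\bp=0$ on $I_t$. So \eqref{WL} gives
\begin{equation}\label{G0A0}
\int_{\O_t^+}\widetilde W+G_0[Q]=A_0(Q)+c_*\int_{I_t}\Delta d .
\end{equation}
Let $\Upsilon$ be a smooth antisymmetric matrix field with $\Upsilon\nu=0$ on $I_t$. The fields $e^{s\Upsilon}Q_*e^{-s\Upsilon}$ are admissible, and their derivative at $s=0$ is $\Psi=[\Upsilon,Q_*]$. On $I_t$, $\Psi$ is a multiple of
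\[
\Psi_0=n\otimes(\nu\times n)+(\nu\times n)\otimes n,
\]
and in particular $\Psi\nu=0$. The corresponding variation of $A_0$ is
\[
-\int_{\O_t^+}\mathcal LQ_*:\Psi+\int_{I_t}\big(\mu\nabla^2d-\p_\nu Q_*\big):\Psi=-\int_{\O_t^+}\p_tQ_*:\Psi,
\]
by \eqref{limit1} and \eqref{limit3}. The variation of $\int\widetilde W$ vanishes, by \eqref{parallel}. Hence \eqref{G0A0} shows that $\int\mathsf f:\Psi+\int_{I_t}\mathsf g:\Psi=0$ for every $\Upsilon$. This means that
\begin{equation}\label{orth}
[\mathsf f,Q_*]=0\ \text{ in }\O_t^+,\qquad\mathsf g:\Psi_0=0\ \text{ on }I_t .
\end{equation}
Since $\DD Q_*=0$ and $\DD\Psi_0=0$, the fields $\DD\mathsf f$ and $\DD\mathsf g$ also satisfy \eqref{orth}.

Now $Q$ and $Q_*$ both lie on the compact manifold $\NN$, and by \eqref{orth} the matrix $\mathsf f$ is normal to $\NN$ at $Q_*$. Therefore $|\mathsf f:U|\leq C|U|^2$. On $I_t$, both $Q$ and $Q_*$ lie on the circle $\{Q[n']:n'\perp\nu\}$, whose tangent at $Q_*$ is $\Psi_0$. Therefore $|\mathsf g:U|\leq C|U|^2$. The same bounds hold for $\DD\mathsf f$ and $\DD\mathsf g$.

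The transport derivative of \eqref{Kform} has the same form as \eqref{Kform}, with $\mathsf f$ and $\mathsf g$ replaced by $\DD\mathsf f+\mathsf f\div\bB$ and $\DD\mathsf g+\mathsf g\div\bB$. So \eqref{Kest} follows from the trace inequality $\|U\|^2_{L^2(I_t)}\leq C\|U\|_{L^2}\|U\|_{H^1}$.

\subsection*{Step 3: conclusion}
Take any sequence $\e_k\downarrow0$. By Theorem \ref{thm1} and Theorem \ref{thm uniform} we may assume that $Q_k=Q_{\e_k}\to Q$ in $C([0,T];L^2)$ and $\DD Q_k\rightharpoonup\DD Q$ in $L^2(\O\times(0,T))$. Write $E_k,G_k$ for the functionals evaluated at $Q_k$, and put $\bar E(t)=\limsup_kE_k(t)$. This function is bounded and measurable. By assumption, $\bar E(0)=0$ and $U(0)=0$.

By Step 1 and Young's inequality, \eqref{main ineq} gives
\begin{multline*}
E_k(t)+\frac12\int_0^t\!\!\int_\O|\DD Q_k|^2+\Big\{G_k(t)-G_k(0)-\int_0^t\dot G_k+\int_0^t\!\!\int_{\O_s^+}\DD Q_k:\p_tQ_*\Big\}\\
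\leq E_k(0)+C\int_0^t\big(E_k+\|Q_k-\bar Q\|_{L^2}^2\big).
\end{multline*}
The functions $\dot G_k$ are uniformly bounded. By \eqref{Gconv} and dominated convergence, the term in braces converges to the same expression formed with $G_0$ and $Q$. Since $Q_*$ is itself transported, we have $\frac d{dt}G_0[Q_*]=\dot G_0[Q_*]$ and $\DD U=\DD Q$. So that limit equals $\mathcal K[Q(t)]-\int_0^t\dot{\mathcal K}[Q]$.

By \eqref{parallel} and \eqref{lsc}, $\|U\|_{H^1}^2\leq C(\bar E+\|U\|_{L^2}^2)$. We take the upper limit in $k$, and use Fatou's lemma and \eqref{Kest}. This gives
\[
\bar E(t)+\frac12\int_0^t\|\DD U\|_{L^2}^2\leq\frac12\bar E(t)+C_1\|U(t)\|_{L^2}^2+C\int_0^t\big(\bar E+\|U\|_{L^2}^2\big).
\]
On the other hand, differentiating $\|U\|^2_{L^2(\O_t^+)}$ yields
\[
(C_1+1)\|U(t)\|_{L^2}^2\leq\frac12\int_0^t\|\DD U\|_{L^2}^2+C\int_0^t\|U\|_{L^2}^2 .
\]
Adding the two inequalities and applying Gr\"onwall's lemma, we get $\bar E=0$ and $U=0$ on $[0,T]$.

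As the sequence was arbitrary, $Q_\e\to\bar Q$ in $C([0,T];L^2)$, and $E_\e[Q_\e(t)]\to0$ for every $t$. By Lemma \ref{lem coercive}, $\no Q_\e(t)\to0$ in $L^2_{loc}(\O_t^+)$. With \eqref{parallel}, this is the strong convergence in $H^1_{loc}$. The initial data are constructed in Appendix \ref{app data}. \qed

\appendix

\section{Proof of Proposition \ref{prop data}}\label{app data}

We use the basic connection at $t=0$. Extend $Q^{in}$ across $I_0$ by reflection to an $H^1$ map $\tilde Q=Q[n]$. The function $s=|n\cdot\nu|=|(\tilde Q+\frac13\mathbb I)\nu|$ is in $H^1$ and has zero trace on $I_0$. Hardy's inequality gives $\int_{\{|d|<2\delta\}}s^2/d^2\leq C$. Using formula \eqref{Gamma} also for vectors which are not orthogonal, we define
\begin{equation}\label{recovery}
Q_\e^{in}=\chi\,\Gamma(d/\e,n,\nu)+(1-\chi)\1_{\O_0^+}Q^{in}.
\end{equation}
By exponential decay, $\mathcal P_0(Q_\e^{in})\leq C\e$, and $Q_\e^{in}\to\1_{\O_0^+}Q^{in}$ in $L^2$. The energy in $\{|d|\geq\delta\}$ is bounded. Also $Q_\e^{in}$ is bounded in $L^\infty\cap W^{1,1}$, so $\int L=O(1)$. By \eqref{WL}, it remains to estimate $\widetilde W+\e^{-2}F$ for $|d|\leq\delta$.

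Since $Q[\nu]$ is parallel, with $z=d/\e$ we have
\[
\sT=\sv\,\sT(\tilde Q),\qquad\sN=\e^{-1}\p_z\Gamma+\sv\,\sN(\tilde Q),
\]
and $\sN(\tilde Q)$ is tangent to $\NN$ at $\tilde Q$. For such a tangent vector $M$ we have $\tilde Q:M=0$ and $|q(M)|\leq Cs|M|$. Moreover $|\bp(\tilde Q)|\leq s$. Hence
\[
|\bp(\p_z\Gamma)|\leq Cse^{-c|z|},\qquad|g(\p_z\Gamma,M)|\leq Cse^{-c|z|}|M| .
\]
By invariance, $\frac12g(\p_z\Gamma)+F(\Gamma)$ is a polynomial in $s^2$ of bounded degree. Its coefficients decay exponentially in $z$, and its value at $s=0$ is $2f(\su,\sv)$. Using \eqref{Zform} and $\e^{-1}e^{-c|d|/\e}\leq C/|d|$, we obtain
\[
\widetilde W+\frac F{\e^2}\leq\frac2{\e^2}f\big(\su(d/\e),\sv(d/\e)\big)+C\Big(1+|\nabla\tilde Q|^2+\frac{s^2}{d^2}\Big).
\]
Since $\int_\R2f(\su,\sv)\,dz=\sigma$, the integral of the right side is $\frac\sigma\e\Hs(I_0)+O(1)$. This proves the proposition.

For Theorem \ref{thm2}, use \eqref{recovery} with $Q^{in}=Q_*(0)$, with its smooth extension, and with $\nu_*$ in place of $\nu$. In the adapted connection we then have $\sT=0$, $\sN=X/\e$, $\bp(\sN)=0$ and $S=0$ for $|d|\leq\delta$. By \eqref{squares} and \eqref{Zform}, $r_\e\leq Cd^2\e^{-2}e^{-c|d|/\e}$ there. Elsewhere $r_\e$ is exponentially small. Hence $E_\e[Q_\e^{in}]=O(\e)$. Since $\mathcal P_0(Q_\e^{in})+\int F(Q_\e^{in})\leq C\e$, condition \eqref{data} with $\Lambda_\e=1$ follows from Lemma \ref{lem lower}, \eqref{H} and \eqref{HA}. \qed

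\section{Proof of Lemma \ref{lem profile}}\label{app profile}

From \eqref{f},
\begin{gather*}
f_u=\tfrac1{12}u(u+1)(u+2)+\tfrac14v^2(u-3),\qquad f_v=\tfrac12v\big(1-3u+\tfrac12u^2+\tfrac32v^2\big),\\
f_{uv}=\tfrac12v(u-3).
\end{gather*}

\emph{Step 1: truncation.}
These formulas give
\begin{align*}
f_u&\leq\tfrac16u&&\text{for }-v\leq u\leq0,\\
f_u&\geq\tfrac{11}{12}(u-1)&&\text{for }u\geq1,\ 0\leq v\leq1,\\
f_v&\geq\tfrac32(v-1)&&\text{for }u\leq1,\ v\geq1.
\end{align*}
Also $f\geq c|(u,v)-(1,1)|^2$ for $u,v\geq1$. Hence $f(u,v)\geq f(\bar u,\bar v)+c|(u,v)-(\bar u,\bar v)|^2$ on $\mathsf C$. This is (ii), since $a$ and $b$ vanish outside $(0,1)$.

\emph{Step 2: existence.}
Minimize
\[
\mathcal E(u,v)=\int_\R\Big(\frac\gamma{12}u'^2+\frac14v'^2+f(u,v)\Big)dz
\]
among paths in $[0,1]^2$ which join $(0,0)$ to $(1,1)$. These are the only zeros of $f$ in the square, so a minimizer $\mathbf w=(\su,\sv)$ exists by the standard argument for two wells, cf.\ \cite{ZS}. The function $f$ is even in $v$, and $f_u\leq0$ for $-1\leq u\leq0$. With Step 1, this shows that replacing $v$ by $|v|$ and then truncating does not increase $\mathcal E$ for paths near the square. So every minimizer solves \eqref{ode} and is real analytic. Its first integral vanishes because $\mathcal E$ is finite, and this gives $\frac\gamma{12}\su'^2+\frac14\sv'^2=f$.

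Let $s>0$ and $\mathbf w_s=\mathbf w(\cdot+s)$. Since $f_{uv}\leq0$ in the square, the componentwise maximum and minimum satisfy
\[
\mathcal E(\max(\mathbf w,\mathbf w_s))+\mathcal E(\min(\mathbf w,\mathbf w_s))\leq2\mathcal E(\mathbf w).
\]
Both are therefore minimizers, and so they are analytic. Each component of the maximum must then coincide on all of $\R$ with that of $\mathbf w$ or with that of $\mathbf w_s$. The limits at $\pm\infty$ exclude the first possibility. Hence $\su$ and $\sv$ are non-decreasing, and by analyticity they increase strictly. The first integral now gives $(\su+\sv)'\geq c\min(\su+\sv,\,2-\su-\sv)$, which implies exponential convergence.

\emph{Step 3: the function $S_0$.}
Let $(\su,\sv)$ be any solution whose components increase strictly from $0$ to $1$. Its first integral vanishes, so $S_0=0$ on its orbit. For fixed $z_2\in[-\infty,\infty]$,
\[
\frac d{dz_1}S_0\big(\su(z_1),\sv(z_2)\big)=\su'(z_1)\Big(f_u\big(\su(z_1),\sv(z_2)\big)-f_u\big(\su(z_1),\sv(z_1)\big)\Big).
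\]
In the square $f_u$ is strictly decreasing in $v$. So this derivative has the sign of $z_1-z_2$, except at isolated points. Hence $S_0>0$ off the closed orbit. The inequality $S_0(s,s)\geq0$ reads
\[
\frac{a(s)^2}{12\gamma}+\frac{b(s)^2}4\leq\frac13s^2(1-s)^2,
\]
and so $a,b\leq3a_0$. This proves (i). Any path in the square joining the two wells satisfies
\[
\mathcal E(u,v)=\mathcal E(\su,\sv)+\int_\R\Big(\frac\gamma{12}\Big(u'-\frac{a(u)}\gamma\Big)^2+\frac14\big(v'-b(v)\big)^2+S_0(u,v)\Big)dz .
\]
Thus any two increasing solutions are both minimizers and have the same orbit. By the first integral they differ by a translation.

\emph{Step 4: the limit $\gamma\to1$.}
For $\gamma=1$ the solution is $\su=\sv=(1+e^{-z})^{-1}$. So $a=b=a_0$, and on the square
\[
S_0=\tfrac1{16}(u-v)^2\big(4u+8v-(u+v)^2\big)\geq\tfrac18(u+v)(u-v)^2 .
\]
Normalize the profiles by $\su(0)+\sv(0)=1$. By compactness, the uniform exponential bounds and uniqueness, they converge in $C^1_{loc}$ to this solution as $\gamma\to1$. Together with $a,b\leq3a_0$, this shows that $a$ and $b$ tend to $a_0$ uniformly on $(-\infty,s_0]$ for every $s_0<1$.

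It remains to treat the end point $1$. Let $\gamma_k\to1$ and $z_k\to\infty$, let $\mathbf w_k$ be the corresponding profiles, and put
\[
\mathbf h_k=\frac{(1,1)-\mathbf w_k(z_k+\cdot)}{|(1,1)-\mathbf w_k(z_k)|}.
\]
The first integral gives $|\mathbf h_k'|\leq C|\mathbf h_k|$. So a subsequence converges in $C^1_{loc}(\R)$ to a non-zero solution of the linearized system
\[
h_1''=7h_1-6h_2,\qquad h_2''=-2h_1+3h_2,
\]
whose components are non-negative and non-increasing. The solutions which are bounded on $[0,\infty)$ are $k_1e^{-z}(1,1)+k_2e^{-3z}(3,-1)$. Non-negativity as $z\to-\infty$ forces $k_2=0$. Hence $\su'/(1-\su)$ and $\sv'/(1-\sv)$ tend to $1$ at $z_k$. This completes the proof of (iii). \qed

\end{document}
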